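\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\scl}{\operatorname{scl}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\tM}{\widetilde{M}}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}{Remark}

\begin{document}

\title{Entropy, simple lifts and stable commutator length\\ of random closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a compact hyperbolic surface. We show that the least degree of a cover of $X$ in which a random closed geodesic of length $T$ becomes simple is asymptotic to $T/(|\chi(X)|\log T)$. For typical geodesics of an arbitrary ergodic geodesic current, the same quantity multiplied by the entropy is a lower bound. We also show that, on a compact negatively curved manifold, a null-homologous closed geodesic that is random with respect to a Gibbs current $C$ has stable commutator length asymptotic to $h(C)\,T/(6\log T)$. This proves the conjecture of Calegari and Walker for hyperbolic manifolds.
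\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a compact oriented hyperbolic surface of genus $g$, and let $M$ be a compact Riemannian manifold of negative curvature. In this paper, we find the exact growth of two topological invariants of a random closed geodesic of length $T$. The first is the degree of the smallest cover of $X$ in which the geodesic becomes simple. The second is its stable commutator length in $\pi_1(M)$. Both have order $T/\log T$, and in both cases the leading constant comes from entropy.

\paragraph{Geodesic currents.} A \textit{geodesic current} on $M$ is a finite measure on the unit tangent bundle $T_1(M)$ that is invariant under the geodesic flow $f_t$ and under $v\mapsto -v$. We normalize currents to have mass one, and write $h(C)$ for the entropy of $C$. A H\"older function $F$ on $T_1(M)$ with $F(-v)=F(v)$ has a unique equilibrium measure, which we call a \textit{Gibbs current}. On $X$, the choice $F=0$ gives the Liouville measure, whose entropy is $1$.

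Fix $\delta>0$. The \textit{random closed geodesic} $\gamma_T$ associated with $F$ is chosen among the primitive oriented closed geodesics with length in $(T-\delta,T]$, with probability proportional to $\exp\int_\gamma F$. For $F=0$ it is uniformly distributed. An event holds \textit{with overwhelming probability} if it fails with probability $O(T^{-a})$ for every $a$. See \S\ref{sec:currents} for more details.

Torkaman \cite{To} proved that the entropy of an ergodic current on $X$ is small when its self-intersection number is small. Thus typical geodesics of a current with positive entropy are far from simple. The self-intersection number does not determine the entropy, however, as any non-simple closed geodesic shows. This suggests the question:

\textit{Which topological invariants of a random closed geodesic measure the entropy exactly?}

By a theorem of Scott \cite{Sc}, a primitive closed geodesic $\gamma$ on $X$ lifts to a simple closed geodesic in some finite cover. The least degree of such a cover is the \textit{simple lifting degree} $\deg(\gamma)$.

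\begin{Thm}\label{thm:deg}
Let $\gamma_T$ be a uniformly random closed geodesic on $X$. For every $\epsilon>0$, with overwhelming probability,
$$
\left|\deg(\gamma_T)\,\frac{\log T}{T}-\frac{1}{|\chi(X)|}\right|\le\epsilon .
$$
\end{Thm}

The stable commutator length $\scl(\gamma)$ measures the least complexity, per unit degree, of a surface bounded by multiples of $\gamma$; see \S\ref{sec:scl}. It recovers the entropy of every Gibbs current, in every dimension.

\begin{Thm}\label{thm:scl}
Let $C$ be a Gibbs current on $M$, and let $\gamma_T$ be the associated random closed geodesic, conditioned to be trivial in $H_1(M;\mathbb R)$. For every $\epsilon>0$, with overwhelming probability,
$$
\left|\scl(\gamma_T)\,\frac{\log T}{T}-\frac{h(C)}{6}\right|\le\epsilon .
$$
\end{Thm}

If $M$ is hyperbolic and $F=0$, the limit is $(\dim M-1)/6$. This case was conjectured by Calegari and Walker \cite[Appendix]{CW}.

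Each theorem is proved in two steps.

\paragraph{Step 1: counting closed geodesics.} The lower bounds express that geodesics of low complexity are rare. For simple lifts, let $N(T,d)$ be the number of primitive closed geodesics on $X$ of length $\le T$ that are covered by a simple closed geodesic in some cover of degree $\le d$.

\begin{Thm}\label{thm:count}
There is a constant $A=A(X)$ such that, for $1\le d\le T$,
$$
\log N(T,d)\le |\chi(X)|\,d\log d+A\,d\log(eT/d).
$$
\end{Thm}

This gives an entropy inequality for all ergodic currents. Theorem \ref{thm:deg} shows that its constant is sharp. As in \cite{To}, we produce closed geodesics by closing up orbit segments that return within a small distance $c_0=c_0(X)$ of their starting point.

\begin{Thm}\label{thm:ergodic}
Let $C$ be an ergodic geodesic current on $X$. For $C$-almost every $v$ the following holds. If $t_n\to\infty$, $d(v,f_{t_n}v)\le c_0$, and $\gamma_n$ is the primitive closed geodesic obtained by closing up $f_{[0,t_n]}(v)$, then
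$$
h(C)\le|\chi(X)|\,\liminf_{n\to\infty}\ \deg(\gamma_n)\,\frac{\log t_n}{t_n}.
$$
\end{Thm}

For $\scl$ we cannot simply count surfaces, because their boundaries may wrap around $\gamma$ arbitrarily often. We count small pieces of them instead; see Proposition \ref{prop:lower}.

\paragraph{Step 2: building surfaces.} For the upper bounds we cut $\gamma_T$ into blocks of length comparable to $\log T$. Each block is closely followed, in the opposite direction, by many other blocks. We glue such blocks in pairs.

\textbf{The idea behind the proof of Theorem \ref{thm:deg}.} Fix a closed geodesic $\alpha$. At the ends of each block, drop long perpendiculars to lifts of $\alpha$ lying on the left. These cut out a right-angled hexagon, of area $\pi$, with one side on the block. The opposite side is an arc from $\alpha$ to $\alpha$. For blocks slightly shorter than $\log T$, almost all these arcs cancel in pairs. Gluing the hexagons accordingly, and doing the same on the right, gives an immersed surface in which $\gamma_T$ is simple. Its area is about $2\pi T/\log T$ and its boundary is negligible, so it extends to a cover of almost the same area.

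\paragraph{Question.} We prove that the constant in Theorem \ref{thm:ergodic} is attained only in the case of the Liouville measure. Is $\deg(\gamma_T)$ asymptotic to $h(C)\,T/(|\chi(X)|\log T)$ for every Gibbs current $C$?

\paragraph{Notes and references.} Patel \cite{Pa} bounded $\deg(\gamma)$ linearly in the length, and Gaster \cite{Ga} showed that linear growth occurs. The problem for random curves was studied by Gupta and Kapovich \cite{GK}. Aougab and Gaster \cite{AG} showed that, for a random word of length $n$ on a punctured surface, the degree lies between constant multiples of $n/\log n$ and $n$. Theorem \ref{thm:count} is a counting argument in the tradition of \cite{BS,AG}. The main point of Theorem \ref{thm:deg} is the matching upper bound. Gluing geometric pieces by equidistribution goes back to Kahn and Markovi\'c \cite{KM}.

Calegari and Maher \cite{CM} found the order of magnitude $n/\log n$ of $\scl$ in hyperbolic groups. Calegari and Walker \cite{CW} found the constant for free groups. The use of tripods for the upper bound, and of combs for the lower bound, is theirs. To carry this out in negative curvature we need a way of cutting a geodesic into nearly independent blocks (Lemma \ref{lem:indep}), and a treatment of overlaps in combs that tolerates approximate matches. We do not address the companion conjecture of \cite{CW} for word metrics on general hyperbolic groups.

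\section{Geodesic currents}\label{sec:currents}

In this section, we recall some facts about Gibbs currents and derive two estimates for $\gamma_T$. We put $L=\log T$ and $G=\pi_1(M)$, and fix a point $z_0\in\tM$. After rescaling, we may assume that the curvature of $M$ is at most $-1$.

The letters $A$ and $c$ denote positive constants that may change from line to line. They may depend on $M$, $F$, $\delta$, and on a parameter $\epsilon$ once it is fixed, but never on $T$. The constant in $O(\epsilon)$ is absolute.

\paragraph{Weights.} Let $C$ be the Gibbs current of $F$, and let $P$ be the pressure of $F$. Let $\tau$ be the average of $P-F$ over orbit segments $f_{[-t_0,t_0]}(v)$. For large $t_0$ this function is positive. It satisfies $\tau(-v)=\tau(v)$ and $\int\tau\,dC=h(C)$. The \textit{weight} of a geodesic segment $\sigma$ is
$$
w(\sigma)=\int_\sigma\tau .
$$
Weight is comparable to length, does not depend on the orientation, and changes by a bounded amount when the endpoints move a bounded distance. We use the following standard facts; see \cite{PPS,PP}.

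\begin{itemize}
\item[(a)] Let $\sigma$ be a segment in $\tM$. Consider the vectors having a lift that is based within a fixed distance of the initial point of $\sigma$, and whose ray passes within that distance of its terminal point. They form a set of $C$-measure at most $Ae^{-w(\sigma)}$. Also, for $k\ge1$, at most $Ake^k$ elements $x\in G$ satisfy $w([z_0,xz_0])\le k$.
\item[(b)] In terms of the endpoints $(\xi,\zeta)$ of geodesics, $C$ lifts to $\theta(\xi,\zeta)\,d\mu(\xi)\,d\mu(\zeta)\,dt$. Here $\mu$ is a non-atomic probability measure on $\partial\tM$, and $\theta$ is positive, symmetric and locally H\"older off the diagonal.
\item[(c)] We have $\mathbb P(\gamma_T=\gamma)\le ATe^{-w(\gamma)}$.
\item[(d)] The probability that $\gamma_T$ is trivial in $H_1(M;\mathbb R)$ is at least $cT^{-b/2}$, where $b$ is the first Betti number \cite{Sh,BL,CS}.
\end{itemize}

By (d), an event of overwhelming probability remains so after conditioning on homology. We therefore work with the unconditioned $\gamma_T$. For $F=0$, fact (d) also holds with integer coefficients \cite{Sh}, so either convention can be used in that case.

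\paragraph{Symbolic coding.} Fix a Markov coding of the flow by a mixing subshift of finite type with a H\"older roof function $r$ \cite{Bo1}. The current $C$ is the image of the suspension of a Gibbs measure $\nu$ on the subshift. The measure $\nu[u]$ of the cylinder of a word $u$ is comparable to $e^{-w}$, where $w$ is the weight of any segment coded by $u$. In particular $\nu[uu']\le A\,\nu[u]\,\nu[u']$. Events that depend on two sets of coordinates separated by a gap of length $j$ are independent up to a factor $1+O(e^{-cj})$ \cite{Bo2}.

Apart from an event of exponentially small probability, which we discard, $\gamma_T$ is coded by a unique cyclic word of the same period. Choosing a first letter, we get a word $\omega$ with $n\le AT$ letters. By (c), each word $u$ satisfies
\begin{equation}\label{eq:dom}
\mathbb P(\omega=u)\le AT\,\nu[u].
\end{equation}

\begin{Lem}\label{lem:equi}
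Fix $a,\kappa>0$ and a H\"older exponent. Let $(\phi_j)$ be a family of at most $T^{1-\kappa}$ non-negative functions on $T_1(M)$, with $\sum\phi_j\le1$, each of H\"older norm at most $T^a$. With overwhelming probability,
$$
\sum_j\left|\frac1{\ell(\gamma_T)}\int_{\gamma_T}\phi_j-\int\phi_j\,dC\right|\le T^{-\kappa/4}.
$$
\end{Lem}

\begin{proof}
Let $\phi$ be one of the functions and let $\bar\phi=\int\phi\,dC$. On the subshift, let $\psi$ be the integral of $\phi-\bar\phi$ along the orbit up to the roof. Then $\psi$ is bounded, has mean zero, and satisfies $\int\psi^2d\nu\le A\bar\phi$. The integral of $\phi-\bar\phi$ over $\gamma_T$ is the sum of $\psi$ over the periodic orbit of $\omega$.

Let $q$ be a large constant times $L$. Replace $\psi$ by its conditional expectation given the coordinates in $[-q,q]$, and omit $q$ terms at each end of $\omega$. This changes the sum by $O(L)$. Split the remaining terms into $4q$ arithmetic progressions of difference $4q$. Under $\nu$, the joint law of the terms in one progression is at most twice the product of their laws.

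Now apply Bernstein's inequality and \eqref{eq:dom}, and sum over $n$. With overwhelming probability, the sum is at most $T^{\kappa/8}\big(1+(T\bar\phi)^{1/2}\big)$ in absolute value. Summing over $j$ with the Cauchy--Schwarz inequality proves the lemma.
\end{proof}

In particular, for each $\epsilon>0$, with overwhelming probability,
\begin{equation}\label{eq:weight}
|w(\gamma_T)-h(C)T|\le\epsilon T .
\end{equation}

\paragraph{Matches.} Two segments of $\gamma_T$ \textit{match} if they have lifts to $\tM$ such that each begins within distance $1$ of the point where the other ends. Their weights then differ by at most $A$. By convexity of the distance function, corresponding subsegments also match.

The correspondence between matching segments reverses the parameter. If two matching segments overlap on $\gamma_T$, we can keep only the part on one side of the fixed point of this correspondence. This gives a non-overlapping match with at least half the weight, up to an additive constant.

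A \textit{system} is a sequence of matching pairs $(I_1,J_1),\dots,(I_s,J_s)$ of segments not crossing the starting point of $\omega$, such that
\begin{itemize}
\item the segments $I_j$ do not overlap one another, and
\item $J_j$ does not overlap any of $I_j,I_{j+1},\dots,I_s$.
\end{itemize}
The \textit{position} of the system is the list of the places in $\omega$ of the letters during which these segments begin and end. Its weight is $\sum w(I_j)$.

\begin{Lem}\label{lem:system}
Fix a position and numbers $w_1,\dots,w_s$. The probability that $\gamma_T$ has a system in this position with $w(I_j)\ge w_j$ for all $j$ is at most $AT^2\prod_j\big(Ae^{-w_j}\big)$.
\end{Lem}

\begin{proof}
Fix $n$, and replace each segment by the subword lying strictly between its first and last letters. Up to a factor $A^s$, the mass $\nu[\omega]$ is at most the product of the masses of the subwords $I_j$ and of the gaps between them.

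Given the subword $J_j$, every orbit segment coded by an allowed value of $I_j$ stays within a bounded distance of a fixed segment of weight at least $w_j-A$. By (a), the allowed values of $I_j$ have total mass at most $Ae^{-w_j}$. Sum over $I_s$, then over $I_{s-1}$, and so on, and finally over the gaps. The result follows from \eqref{eq:dom} on summing over $n$.
\end{proof}

\section{Simple lifts}\label{sec:lifts}

In this section, we prove Theorems \ref{thm:count}, \ref{thm:ergodic} and \ref{thm:deg}. We write $|\chi|=|\chi(X)|=2g-2$.

\paragraph{Proof of Theorem \ref{thm:count}.} By the Frobenius formula, the number of homomorphisms from $\pi_1(X)$ to the symmetric group $S_n$ is
$$
(n!)^{2g-1}\sum_\rho(\dim\rho)^{2-2g}\le 2^n(n!)^{2g-1},
$$
where $\rho$ runs over the irreducible representations of $S_n$. Each connected cover of degree $n$ arises from at least $(n-1)!$ homomorphisms. So there are at most $d^22^dd^{|\chi|d}$ connected covers of degree $\le d$.

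Fix a geodesic triangulation of $X$ whose vertices lie on no closed geodesic. A closed geodesic $\gamma$ of length $\le T$ crosses its edges at most $AT$ times. Lift the triangulation to a cover $Y$ of degree $\le d$, and suppose that a simple closed geodesic of $Y$ covers $\gamma$. This geodesic contains an arc that begins and ends on edges, projects once around $\gamma$, and is embedded except possibly at its endpoints.

The sequence of edges crossed by this arc determines $\gamma$. The sequence is in turn determined by two pieces of data: the number of times the arc cuts each corner of each triangle of $Y$, and the places of its two endpoints among the crossing points. There are at most $Ad$ corners, and the numbers add up to at most $AT$. Hence $Y$ accounts for at most
$$
\binom{AT+Ad}{Ad}(AdT)^2
$$
geodesics $\gamma$. The logarithm of this number is at most $Ad\log(eT/d)$, after increasing $A$. \qed

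\paragraph{Proof of Theorem \ref{thm:ergodic}.} Let $h=h(C)$, and fix $0<\epsilon<h/2$. Let $B_T(v,r)$ be the set of vectors whose orbits stay within $r$ of the orbit of $v$ up to time $T$. Put
$$
E_{T,r}=\{v:\ C(B_T(v,r))\le e^{-(h-\epsilon)T}\}.
$$
By the Brin--Katok theorem \cite{BK}, for almost every $v$ there is a rational $r>0$ such that $v\in E_{T,r}$ for all large integers $T$.

Let $\mathcal S_T$ be the set of primitive closed geodesics of length $\le T+2$ with
$$
\deg(\gamma)\le\frac{(h-2\epsilon)T}{|\chi|\log T}.
$$
By Theorem \ref{thm:count}, $|\mathcal S_T|\le e^{(h-2\epsilon+o(1))T}$. By the Anosov closing lemma, $f_{[0,t_n]}(v)$ stays within a small fixed distance of $\gamma_n$. In negative curvature, the vectors that follow a given geodesic of $\mathcal S_T$ in this way up to time $T$ are covered by $A(r)\,T$ sets $B_T(\cdot,r/2)$. Any such set that meets $E_{T,r}$ has measure at most $e^{-(h-\epsilon)T}$.

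Thus the vectors of $E_{T,r}$ that follow some member of $\mathcal S_T$ have measure at most $e^{-(\epsilon-o(1))T}$. By the Borel--Cantelli lemma, for almost every $v$ we have $\gamma_n\notin\mathcal S_{\lfloor t_n\rfloor}$ for all large $n$. Let $\epsilon\to0$. \qed

\paragraph{Choosing perpendiculars.} For the rest of this section $F=0$, so $C$ is the Liouville measure. Fix a closed geodesic $\alpha$ on $X$ and a number $0<\epsilon<1/10$, and set
$$
R=\epsilon L,\qquad k=(1-3\epsilon)L .
$$
Fix a smooth non-zero function $\beta\ge0$ supported in $[-1,1]$.

Let $v\in T_1(\HH^2)$, and let $\alpha'$ be a lift of $\alpha$ that lies to the left of the geodesic through $v$, at positive distance $\rho$. Let $t$ be the signed distance from $v$ to the foot of the common perpendicular. Define
$$
b(v,\alpha')=\beta(\rho-R)\,\beta(t),\qquad Z(v)=\sum_{\alpha'}b(v,\alpha'),
$$
where $b=0$ for all other lifts. The function $Z$ descends to $T_1(X)$. Its mean $\bar Z$ is comparable to $e^R$.

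\begin{Lem}\label{lem:Z}
We have $Z(v)=\bar Z\,(1+O(e^{-cR}))$, uniformly in $v$.
\end{Lem}

\begin{proof}
The sum has $O(e^R)$ non-zero terms, each with bounded derivative. So $Z$ is $Ae^R$-Lipschitz.

Let $\varphi$ be a smooth function on $T_1(X)$. By unfolding, $\bar Z^{-1}\int Z\varphi\,dC$ is an average, over $\rho$ and $t$, of the mean of a bounded translate of $\varphi$ over $f_\rho(N\alpha)$. Here $N\alpha$ is the unit normal bundle of $\alpha$. By exponential mixing \cite{Ra}, the curves $f_\rho(N\alpha)$ equidistribute with error $O(e^{-c\rho}\|\varphi\|_{C^j})$ for some fixed $j$. Now take for $\varphi$ a bump function of integral one at $v$, with radius $e^{-c'R}$ for a small $c'>0$.
\end{proof}

To \textit{choose a lift at $v$} means to pick $\alpha'$ with probability $b(v,\alpha')/Z(v)$. Choose lifts $\alpha_1$ at $v$ and $\alpha_2$ at $f_kv$, independently. They are disjoint. Their common perpendicular projects to an oriented arc $\eta$ in $X$, which we call the \textit{label}. We write $\bar\eta$ for the reversed arc. Since $\pi_1(X)$ has no torsion, $\bar\eta\ne\eta$.

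Let $\phi_\eta(v)$ be the probability of obtaining $\eta$. Labels have length at most $k+2R+A$, so at most $AT^{1-\epsilon}$ of them occur. The functions $\phi_\eta$ add up to $1$ and are $T^A$-Lipschitz.

\begin{Lem}\label{lem:sym}
We have $\sum_\eta\left|\int\phi_\eta\,dC-\int\phi_{\bar\eta}\,dC\right|\le AT^{-c}$.
\end{Lem}

\begin{proof}
Fix a lift of $\eta$, joining $\alpha_1$ to $\alpha_2$. By unfolding and Lemma \ref{lem:Z},
$$
\int\phi_\eta\,dC=\frac{1+O(T^{-c})}{\bar Z^2}\int_{T_1(\HH^2)}b(v,\alpha_1)\,b(f_kv,\alpha_2)\,dC(v).
$$
The rotation by $\pi$ about the midpoint of the lifted arc exchanges $\alpha_1$ and $\alpha_2$. It preserves orientation and the Liouville measure. So the last integral is the same for $\eta$ and for $\bar\eta$.
\end{proof}

\begin{Lem}\label{lem:marks}
With overwhelming probability, we can mark points on $\gamma_T$ and pick a lift with $b>0$ at each of them so that
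\begin{itemize}
\item consecutive marks are between $k$ and $3k$ apart along $\gamma_T$, and
\item all but $AT^{1-c}$ of the blocks between consecutive marks are grouped in pairs with labels $\eta$ and $\bar\eta$.
\end{itemize}
\end{Lem}

\begin{proof}
Fix $\gamma=\gamma_T$ for which the conclusion of Lemma \ref{lem:equi} holds for the family $(\phi_\eta)$. Divide $\gamma$ into arcs of equal length $K\in[T^{\epsilon/2},2T^{\epsilon/2}]$. In each arc, independently, place marks with spacing $k$ and a uniformly random offset, omitting the mark within $k$ of the end. Choose lifts independently at all marks. At most $T/K$ blocks run from one arc to the next.

Let $N_\eta$ count the remaining blocks with label $\eta$. Taking expectations over these choices,
$$
\sum_\eta\Big|\,\mathbb E N_\eta-\frac1k\int_\gamma\phi_\eta\Big|\le \frac{AT}{K}.
$$
Each $N_\eta$ is a sum of independent variables with values in $[0,K]$, so its variance is at most $K\,\mathbb EN_\eta$. By the Cauchy--Schwarz inequality,
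$$
\mathbb E\sum_\eta|N_\eta-\mathbb EN_\eta|\le A\,(T^{1-\epsilon}\cdot KT)^{1/2}\le AT^{1-\epsilon/4}.
$$
Together with Lemmas \ref{lem:equi} and \ref{lem:sym}, this shows that some choice has $\sum_\eta|N_\eta-N_{\bar\eta}|\le AT^{1-c}$.
\end{proof}

\paragraph{Completing to a cover.} We use the quantitative form of Scott's theorem due to Lazarovich, Levit and Minsky.

\begin{Thm}[\cite{LLM}]\label{thm:LLM}
There is a constant $A=A(X)$ with the following property. Let $S$ be a compact surface with geodesic boundary that is isometrically embedded in some cover of $X$. Then $S$ embeds, compatibly with the maps to $X$, in a finite cover of area at most $\Area(S)+A\,\ell(\partial S)$.
\end{Thm}

\paragraph{Proof of Theorem \ref{thm:deg}.} The lower bound follows from Theorem \ref{thm:count} and (c). Indeed, at most $e^{(1-\epsilon+o(1))T}$ geodesics of length $\le T$ have $\deg(\gamma)\le(1-\epsilon)T/(|\chi|L)$.

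For the upper bound, take marks on $\gamma=\gamma_T$ as in Lemma \ref{lem:marks}, and lift them to a geodesic $\tilde\gamma\subset\HH^2$. Let $\alpha_i$ and $\alpha_{i+1}$ be the lifts picked at consecutive marks. Their projections to $\tilde\gamma$ are disjoint intervals of length $O(e^{-R})$. So the three geodesics $\tilde\gamma,\alpha_i,\alpha_{i+1}$ are disjoint, and none separates the other two. With their common perpendiculars they bound a right-angled hexagon $H_i$. Its sides are, in order:
\begin{quote}
a segment of $\tilde\gamma$; a perpendicular $p_{i+1}$; a segment of $\alpha_{i+1}$; the label $\eta_i$; a segment of $\alpha_i$; a perpendicular $p_i$.
\end{quote}

The sides $p_i$ have length $R+O(1)$, and $\eta_i$ has length at least $k+2R-A$. Let $x$ be the length of the side on $\alpha_i$. The hexagon formula \cite[Theorem 2.4.1]{Bu} gives
$$
\cosh x=\coth p_i\,\coth\eta_i+\frac{\cosh p_{i+1}}{\sinh p_i\,\sinh\eta_i}=1+O(e^{-2R}).
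$$
Hence $x=O(e^{-R})$, and the same holds for the side on $\alpha_{i+1}$.

Take one hexagon for each block of $\gamma$, and glue consecutive hexagons along the sides $p_i$. We get an annulus, mapped to $X$ by a local isometry, with $\gamma$ as one boundary component. Each $H_i$ lies to the right of the oriented arc $\eta_i$. If blocks $i$ and $j$ are paired, then $\eta_j=\bar\eta_i$, so $H_i$ and $H_j$ lie on opposite sides of this arc. We may therefore glue them along it, and the map remains a local isometry.

Repeat the whole construction on the right of $\gamma$, and glue the two surfaces along $\gamma$. The result is a compact connected hyperbolic surface $S_0$, with a local isometry to $X$, in which $\gamma$ is a simple closed geodesic. Its boundary consists of the sides on lifts of $\alpha$ and the unpaired labels, and these meet at interior angles $\pi$ or $\pi/2$. So the boundary is locally convex. There are at most $2T/k$ hexagons, each of area $\pi$. Thus
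$$
\Area(S_0)\le\frac{2\pi T}{k},\qquad \ell(\partial S_0)\le ATe^{-R}+AT^{1-c}L=o(T/L).
$$

By convexity, $S_0$ embeds in the cover of $X$ corresponding to $\pi_1(S_0)$, and contains the convex core $S$ of this cover. The core contains $\gamma$, has geodesic boundary, and satisfies $\ell(\partial S)\le\ell(\partial S_0)$. Theorem \ref{thm:LLM} now gives
$$
\deg(\gamma)\le\frac{2\pi T/k+o(T/L)}{2\pi|\chi|}=\frac{1+o(1)}{1-3\epsilon}\cdot\frac{T}{|\chi|L}.
$$
Since $\epsilon$ is arbitrary, the theorem follows. \qed

\begin{Remark}
Some authors ask only that a power of $\gamma$ lift to a simple curve. Our lower bounds hold for this weaker notion and our upper bound for the stronger one. Theorems \ref{thm:deg} and \ref{thm:ergodic} are therefore true with either definition.
\end{Remark}

\section{Stable commutator length}\label{sec:scl}

In this section, we prove Theorem \ref{thm:scl}.

\paragraph{Admissible surfaces.} Let $\Gamma$ be a finite sum of homotopically non-trivial loops in $M$ that is trivial in $H_1(M;\mathbb R)$. A compact oriented surface $S\to M$ with no closed components is \textit{admissible of degree $m$} if its boundary components cover the loops of $\Gamma$ positively, with total degree $m$ over each loop. Since $G$ has no torsion, no component of $S$ is a disk. We have
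$$
\scl(\Gamma)=\inf_S\frac{-\chi(S)}{2m}.
$$
The function $\scl$ extends to a seminorm on null-homologous real chains, modulo conjugation and the relations $x^j=j\,x$. See \cite[Chapter 2]{Ca}.

We also need the crude bound
\begin{equation}\label{eq:crude}
\scl(\Gamma)\le A\cdot(\text{total word length of }\Gamma).
\end{equation}
To see it, use pairs of pants to split each loop into generators of $G$. What remains lies in a fixed finite-dimensional space, on which $\scl$ is a seminorm.

\paragraph{Tripods.} Consider a finite collection of cyclic words whose letters are non-trivial elements of $G$. Suppose that each word has non-trivial product, and let $N$ be the total number of letters. The junction between consecutive letters $x^{-1}$ and $y$ is a \textit{corner of type $(x,y)$}. Let $p(x,y)$ be the proportion of corners of this type, and let $\pi(x)$ be the proportion of letters equal to $x$.

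\begin{Lem}\label{lem:tripod}
Suppose that $\pi(x)=\pi(x^{-1})$ for all $x$, and put $\Delta=\sum_{x,y}|p(x,y)-\pi(x)\pi(y)|$. Then the sum of the cyclic words has $\scl\le(1+6\Delta)N/12$.
\end{Lem}

\begin{proof}
For each occurrence of a letter $y$ and each occurrence of $y^{-1}$, take a rectangle joining them, with multiplicity $1/(N\pi(y))$. Each letter is covered with total multiplicity $1$, so the rectangles have total multiplicity $N/2$. An end of a rectangle corresponds to an ordered pair of corners of types $(x,y)$ and $(y,z)$.

Three corners of types $(x,y)$, $(y,z)$, $(z,x)$ determine three such ends, which can be joined at a trivalent vertex. Let $q(x,y)=\min\big(1,\pi(x)\pi(y)/p(x,y)\big)$. Give each such ordered triple of corners the multiplicity
$$
\frac{q(x,y)\,q(y,z)\,q(z,x)}{3N^2\,\pi(x)\pi(y)\pi(z)}.
$$
A given end can occupy three places in a triple, and there are $Np(z,x)$ choices for the third corner. So this end is used with total multiplicity at most
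$$
\frac{Np(z,x)\,q(z,x)}{N^2\pi(x)\pi(y)\pi(z)}\le\frac1{N\pi(y)},
$$
which is the amount available. Put $u(x,y)=\min\big(1,p(x,y)/\pi(x)\pi(y)\big)$. The total multiplicity of the vertices is
$$
\frac N3\sum_{x,y,z}\pi(x)\pi(y)\pi(z)\,u(x,y)\,u(y,z)\,u(z,x)\ge\frac N3(1-3\Delta).
$$

Multiply all multiplicities by a common denominator $m$, and attach the rectangles to the vertices. At each corner, the number of unattached rectangles over the incoming letter equals the number over the outgoing letter. Pair these off arbitrarily. This arranges the remaining ends in cycles, and we add one vertex for each cycle. The resulting ribbon graph thickens to an admissible surface of degree $m$, with
$$
-\chi\le\frac{mN}{2}-\frac{mN}{3}(1-3\Delta)=\frac{mN}{6}(1+6\Delta).\qedhere
$$
\end{proof}

\paragraph{Cutting a geodesic into letters.} Fix a small $\epsilon>0$ and put $k=(\frac12-2\epsilon)L$. Choose a symmetric Lipschitz function $\psi:\partial\tM\times\partial\tM\to[0,1]$ such that
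\begin{itemize}
\item $\psi$ vanishes near the diagonal;
\item $\psi=1$ on geodesics passing within $\operatorname{diam}(M)$ of $z_0$;
\item $\int(1-\psi)\,d\mu\,d\mu\le\epsilon$.
\end{itemize}

Take a geodesic of $\tM$ with endpoints $(\xi,\zeta)$, and parametrize it by weight. For $x\in G$, let $t_x$ be the parameter of the point nearest to $xz_0$. Define
$$
b_x(s)=\frac{\psi}{\theta}(x^{-1}\xi,x^{-1}\zeta)\cdot\max\Big(0,\,1-\frac{|t_x-s|}{W}\Big),\qquad Z(s)=\sum_{x\in G}b_x(s).
$$
Here $W$ is a large constant. Only points $xz_0$ within a bounded distance of the point $s$ contribute. The sum $Z(s)$ is a positive H\"older function of the tangent vector at $s$, projected to $T_1(M)$.

Let $\hat C=\tau C/h(C)$. This probability measure is invariant and ergodic for the flow parametrized by weight. By the ergodic theorem, we can fix $W$ so large that
\begin{equation}\label{eq:Zmean}
\int|Z/\bar Z-1|\,d\hat C\le\epsilon,\qquad\text{where }\bar Z=\int Z\,d\hat C .
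\end{equation}

Given a vector $v$, let $s_0$ be its parameter. Choose times $s_i$, $i\in\mathbb Z$, whose increments are independent and uniform in $[k,(1+\epsilon)k]$. At each $s_i$, independently, choose $g_i=x$ with probability $b_x(s_i)/Z(s_i)$. The \textit{letters} of the geodesic are the elements $g_i^{-1}g_{i+1}$.

Let $\phi_{x,y}(v)$ be the probability that $(g_0^{-1}g_{-1},\,g_0^{-1}g_1)=(x,y)$. These functions descend to $T_1(M)$, add up to $1$, and have H\"older norms at most $T^A$. By (a), at most $e^{(1+2\epsilon)k}$ letters occur when $T$ is large. So at most $T^{1-2\epsilon}$ of the functions are non-zero. Put
$$
p_C(x,y)=\int\phi_{x,y}\,d\hat C .
$$

\begin{Lem}\label{lem:indep}
The two marginals of $p_C$ are the same distribution $\pi_C$, and $\pi_C(x)=\pi_C(x^{-1})$. For large $T$,
$$
\sum_{x,y}|p_C(x,y)-\pi_C(x)\pi_C(y)|=O(\epsilon).
$$
\end{Lem}

\begin{proof}
The construction and the measure $\hat C$ are invariant under $v\mapsto-v$, so the marginals agree. The sequence of letters is stationary, so $g_{-1}^{-1}g_0$ and $g_0^{-1}g_1$ have the same law. This gives the symmetry of $\pi_C$.

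Translate the picture so that $g_0=1$. By (b) and unfolding, the law of $(\xi,\zeta,s_0)$ is a constant times
$$
\frac{\bar Z}{Z(s_0)}\,\psi(\xi,\zeta)\max\Big(0,\,1-\frac{|t_1-s_0|}{W}\Big)\,d\mu(\xi)\,d\mu(\zeta)\,ds_0 .
$$
The density $\theta$ has cancelled. By \eqref{eq:Zmean}, deleting the factor $\bar Z/Z(s_0)$ changes this law by at most $\epsilon$ in $L^1$. So the law of $(\xi,\zeta)$ is within $O(\epsilon)$ of $\mu\otimes\mu$ in total variation.

Given $(\xi,\zeta,s_0)$, the elements $g_{-1}$ and $g_1$ are independent. Now keep $\zeta$ fixed, and change $\xi$ and $s_0$ within the support of the above law. The old and new geodesics are forward asymptotic. After a bounded shift of parameter, the numbers $b_x(s)$ for the two geodesics agree up to $O(e^{-ck})$ when $s-s_0\ge k$. A bounded shift changes the law of $s_1$ by $O(1/k)$.

Hence, up to $o(1)$ in total variation, the conditional law of $g_1$ depends only on $\zeta$. Likewise the conditional law of $g_{-1}$ depends only on $\xi$. It follows that $p_C$ is within $O(\epsilon)$ of a product measure, and therefore within $O(\epsilon)$ of the product of its marginals.
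\end{proof}

\begin{Prop}\label{prop:upper}
With overwhelming probability, if $\gamma_T$ is null-homologous then
$$
\scl(\gamma_T)\le(1+O(\epsilon))\,\frac{w(\gamma_T)}{6L}.
$$
\end{Prop}

\begin{proof}
Write $\gamma=\gamma_T$, and regard it also as an element of $G$. Put $p_\gamma(x,y)=w(\gamma)^{-1}\int_\gamma\tau\phi_{x,y}$. Apply Lemma \ref{lem:equi} to the functions $\tau\phi_{x,y}/\max\tau$. With overwhelming probability,
\begin{equation}\label{eq:pgamma}
\sum_{x,y}|p_\gamma(x,y)-p_C(x,y)|\le AT^{-c}.
\end{equation}
Fix such a $\gamma$.

Cut $j$ periods of the axis of $\gamma$ into letters, using elements $g_0,\dots,g_N$ chosen as above, except that we take $g_N=\gamma^jg_0$. We obtain a cyclic word representing $\gamma^j$, with $N\le j\,w(\gamma)/k$ letters, each of word length at most $AL$. As $j\to\infty$, the times $s_i$ almost surely equidistribute modulo $w(\gamma)$, and the proportions of the corner types tend to $p_\gamma$. Fix an outcome and a large $j$ for which \eqref{eq:pgamma} holds for the actual proportions.

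Since $\pi_C$ is symmetric, we can make each letter occur as often as its inverse by adding at most $AT^{-c}N$ cyclic words of one letter each. The whole collection is then null-homologous. Since $\gamma$ is null-homologous, so is the sum of the added words. By \eqref{eq:crude}, this sum has $\scl\le AT^{-c}NL$.

By Lemma \ref{lem:indep} and \eqref{eq:pgamma}, the whole collection satisfies the hypothesis of Lemma \ref{lem:tripod} with $\Delta=O(\epsilon)$. Therefore
$$
j\,\scl(\gamma)\le(1+O(\epsilon))\frac N{12}+AT^{-c}NL\le(1+O(\epsilon))\,\frac{j\,w(\gamma)}{12k}.\qedhere
$$
\end{proof}

\paragraph{Ribbon graphs.} We turn to the lower bound. The first step converts an admissible surface into a collection of matches.

\begin{Lem}\label{lem:bands}
Let $S$ be admissible of degree $m$ for a closed geodesic $\gamma$. Then $S$ has a trivalent spine with $E=3|\chi(S)|$ edges, with the following property. To the two sides of each edge we can assign segments of $\partial S$ that match or are points. These segments do not overlap, they occur in the cyclic order given by the spine, and they cover all of $\partial S$ except for a set of length at most $AE$.
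\end{Lem}

\begin{proof}
No component of $S$ is an annulus, because no positive power of $\gamma$ is conjugate to a negative power. Triangulate $S$ with one vertex on each boundary circle. There are at most $AE$ triangles. Homotope the map so that the boundary runs along $\gamma$ at unit speed and every edge is a geodesic segment.

In each triangle, mark the three points that cut the sides so that the two pieces at any vertex have equal length. Pair the points on these two pieces that are equidistant from the vertex, and join paired points by disjoint arcs. Since the curvature is at most $-1$, a pair at distance $t$ from the marked points is joined in $M$, in the right homotopy class, by a path of length at most $Ae^{-t}$. Call this length the \textit{jump} of the arc.

The arcs concatenate into leaves, and the pairings preserve length. So almost every leaf that starts on $\partial S$ ends on $\partial S$. At most $AE$ leaves starting on $\partial S$ hit a vertex or a marked point. Their starting points cut $\partial S$ into at most $AE$ intervals, and over each interval the leaves form a band of parallel arcs.

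The integral over $\partial S$ of the total jump of a leaf is at most $AE$. Discard the leaves whose total jump exceeds $1$. This loses length at most $AE$. Next consider a band of boundary-parallel leaves. Each of its leaves joins two points of the same lift of $\gamma$, and their parameters have constant sum. The remaining leaves of such a band therefore occupy a set of length at most $1$. Discard these too.

The leaves that are left are disjoint essential arcs. In each isotopy class they span a rectangle, whose two sides on $\partial S$ match. Different classes give non-overlapping rectangles. Complete these classes to a maximal system of disjoint, non-isotopic essential arcs, and take the dual spine.
\end{proof}

\paragraph{Windows.} Cut the word $\omega$ into subwords having between $L^2$ and $2L^2$ letters. The corresponding segments of $\gamma_T$ are called \textit{windows}. A window is \textit{bad} if it contains either
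\begin{itemize}
\item a segment of weight $\ge\epsilon L$ that matches a non-overlapping segment in the same window, or
\item a segment of weight $\ge(1+\epsilon)L$ that matches a segment in another window.
\end{itemize}

\begin{Lem}\label{lem:typical}
With overwhelming probability, the following hold.
\begin{enumerate}
\item No segment of weight $\ge L^{3/2}$ matches another segment.
\item At most $AT^{1-\epsilon/2}$ windows are bad.
\item Consider a system of at most $2L$ matches, each of whose segments lies inside a window. If it involves $s$ windows, then its weight is at most $sL+L^{3/2}$.
\end{enumerate}
\end{Lem}

\begin{proof}
A match as in part 1 contains a non-overlapping match of weight at least $L^{3/2}/10$ that avoids the starting point of $\omega$. There are at most $AT^4$ positions for it. Apply Lemma \ref{lem:system}.

For part 2, let $j=\lceil T^{1-\epsilon/2}\rceil$ and suppose that $3j$ windows are bad. Choose a witnessing match for each. Draw an arrow from each of these windows to the window containing the partner segment, if that window is different. A graph with at most one arrow leaving each vertex is $3$-colorable. So we can select $j$ bad windows with no arrows between them, and their matches form a system. By Lemma \ref{lem:system}, the probability of this is at most
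$$
AT^2\binom{AT}{j}\Big(AL^8\big(T^{-\epsilon}+T\cdot T^{-1-\epsilon}\big)\Big)^j\le AT^2\big(AL^8T^{-\epsilon/2}\big)^j .
$$

For part 3, note that $s\le4L$. There are at most $(AT)^s$ choices of the windows. There are then at most $\exp(AL\log L)$ choices of the position and of the integer parts of the weights. By Lemma \ref{lem:system}, the probability of failure is at most $\exp(AL\log L-L^{3/2})$.
\end{proof}

\begin{Prop}\label{prop:lower}
With overwhelming probability, if $\gamma_T$ is null-homologous then
$$
\scl(\gamma_T)\ge(1-O(\epsilon))\,\frac{w(\gamma_T)}{6L}.
$$
\end{Prop}

\begin{proof}
Assume the conclusions of Lemma \ref{lem:typical}. Let $S$ be an admissible surface of degree $m$ for $\gamma=\gamma_T$, and take the spine given by Lemma \ref{lem:bands}. All error terms below are uniform in $S$. Give each edge $e$ the smaller weight $w(e)$ of its two segments. Then
$$
2\sum_e w(e)\ge m\,w(\gamma)-AE .
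$$

\textit{Colors.} Each corner of the spine corresponds to a gap between consecutive segments on $\partial S$. Choose a point in this gap, and color the corner by the window containing that point. Call an edge \textit{irregular} if, along one of its two sides, $\partial S$ passes from one window to the next between the two corners. The number $I$ of irregular edges is at most $AmT/L^2$, and each boundary circle runs along one of them.

Each side of a regular edge has the color of the two corners at its ends. A regular edge is \textit{monochromatic} if its two sides have the same color.

We reset the weight to zero on three kinds of edges.
\begin{itemize}
\item Irregular edges. By part 1 of Lemma \ref{lem:typical}, this loses at most $IL^{3/2}=o(mT)$.
\item Edges with a side in a bad window. By part 2, this loses $o(mT)$.
\item All other monochromatic edges. Each has weight at most $2\epsilon L+A$, since its window is not bad.
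\end{itemize}
Let $Q$ be the total weight that remains. Every edge now has weight at most $(1+\epsilon)L$, and
\begin{equation}\label{eq:Q}
m\,w(\gamma)\le2Q+O(\epsilon)\,LE+o(mT).
\end{equation}

\textit{Flips.} At each end of an edge there is one corner \textit{opposite} to it. A regular edge is never a loop, since one side of a loop in a trivalent ribbon graph is an entire boundary circle.

Suppose that a monochromatic edge has opposite corners of different colors. Perform a Whitehead move on this edge. Regard the new edge as regular, of weight zero, with its sides colored by those two corners. All other edges keep their segments, colors, weights and cyclic order along $\partial S$. The number of monochromatic edges decreases by one. After finitely many moves we have:
\begin{itemize}
\item[$(*)$] the two corners opposite to a monochromatic edge have the same color.
\end{itemize}

\textit{Combs.} Remove from the boundary circles the sides of irregular edges, and divide what is left into runs of at most $L$ consecutive sides. We need at most $2I+AE/L$ runs.

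Consider a run along edges $e_1,\dots,e_v$. Its segments all lie in one window $a$, and they do not overlap on $\gamma$. Let $b_i$ be the color of the other side of $e_i$. Let the \textit{tooth} $e_i'$ be the edge opposite to the corner that precedes the $i$-th side of the run. For $i\ge2$, if $e_i'$ has positive weight, then its sides have colors $b_{i-1}$ and $b_i$.

Call an index $i\ge3$ \textit{fresh} if $b_i\notin\{a,b_1,\dots,b_{i-1}\}$, and let $s$ be the number of fresh indices. If $i$ is fresh, then $b_{i-1}\ne a$. Otherwise $e_{i-1}$ would be monochromatic, with opposite corners of colors $b_{i-2}$ and $b_i$, and $(*)$ would give $b_i=b_{i-2}$.

Now list the following matches, omitting those of weight zero:
\begin{itemize}
\item first the teeth $e_i'$ with $i$ fresh, in increasing order of $i$, taking the segment in $b_i$ as the first member of the pair;
\item then the edges $e_i$, taking the segment in $a$ as the first member.
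\end{itemize}
This list is a system. Indeed, the second segment of a listed tooth $e_i'$ lies in $b_{i-1}$, which differs from $a$ and from every fresh window $b_j$ with $j\ge i$. The second segment of a listed edge $e_i$ lies outside $a$, since monochromatic edges have weight zero.

The system involves at most $s+3$ windows. By part 3 of Lemma \ref{lem:typical}, its weight is at most $(s+3)L+L^{3/2}$. Each of the other $v-s$ teeth has weight at most $(1+\epsilon)L$. Hence
\begin{equation}\label{eq:comb}
\sum_{i=1}^v\big(w(e_i)+w(e_i')\big)\le(1+\epsilon)\,vL+2L^{3/2}.
\end{equation}

\textit{Summation.} Add the inequalities \eqref{eq:comb} over all runs. Each edge has two sides and is opposite to two corners, so its weight is counted four times. The only exceptions come from the $2I$ corners that precede sides of irregular edges, and these account for weight at most $4IL$. The runs contain at most $2E$ sides in total. Thus
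$$
4Q\le2(1+\epsilon)LE+2L^{3/2}\Big(2I+\frac{AE}{L}\Big)+4IL\le(2+O(\epsilon))\,LE+o(mT).
$$
Combining this with \eqref{eq:Q} gives $m\,w(\gamma)\le(1+O(\epsilon))LE+o(mT)$. Since $w(\gamma)\ge cT$ and $-\chi(S)/2m=E/6m$, the proposition follows.
\end{proof}

\paragraph{Proof of Theorem \ref{thm:scl}.} Combine Propositions \ref{prop:upper} and \ref{prop:lower} with \eqref{eq:weight}. With overwhelming probability, either $\gamma_T$ is non-trivial in $H_1(M;\mathbb R)$, or
$$
\scl(\gamma_T)=(1+O(\epsilon))\,\frac{h(C)\,T}{6\log T}.
$$
By (d), the same estimate holds with overwhelming probability after conditioning on trivial homology. Since $\epsilon$ is arbitrary, the theorem follows. \qed

\end{document}
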